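\documentclass[12pt,a4paper]{amsart}
\usepackage[shortlabels]{enumitem}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\ind}{\mathbf 1}
\newcommand{\boxdim}{\operatorname{dim}_\square}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\interior}{\operatorname{int}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\tr}{\operatorname{tr}}

\title[Circle Squaring with Boundaries of Optimal Dimension]{Circle Squaring with Locally Closed Pieces and Boundaries of Optimal Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Laczkovich solved Tarski's Circle Squaring Problem by showing that a disk can be cut into finitely many pieces whose translates partition a square. M\'ath\'e, Noel and Pikhurko obtained pieces whose boundaries have upper Minkowski dimension at most $1.987$, and Unger, Varadarajan and Weilacher obtained pieces that are both $F_\sigma$ and $G_\delta$.

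We square the circle by isometries so that every piece is the intersection of an open and a closed set and has boundary of Minkowski dimension exactly $1$. With translations only and $N$ pieces, the optimal dimension is $1+\Theta(1/N)$, and the pieces can again be locally closed. The constructions apply to all bounded subsets of $\R^k$ of equal positive measure whose boundaries have upper Minkowski dimension less than $k$. For $k\ge3$ we also show that any two Jordan measurable sets of equal positive measure are equidecomposable with Jordan measurable pieces.
\end{abstract}

\maketitle

\section{Introduction}

Two subsets of $\R^k$ are \emph{equidecomposable} if one of them has a finite partition whose pieces can be moved by isometries so as to partition the other. In 1925, Tarski~\cite{Tarski} asked whether this holds for a disk and a square of the same area. Laczkovich~\cite{L90} proved that it does, and that translations suffice. He then found a general criterion. To state it, let $\lambda$ be Lebesgue measure, let $N_r(X)$ be the least number of closed balls of radius $r$ that cover a bounded set $X$, and let
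\[
\boxdim(X):=\limsup_{r\to0^+}\frac{\log N_r(X)}{\log(1/r)}
\]
be the \emph{upper Minkowski dimension} of $X$.

\begin{theorem}[Laczkovich~\cite{L92}]\label{th:L}
Bounded sets $A,B\subseteq\R^k$ with $\lambda(A)=\lambda(B)>0$ and $\boxdim(\partial A),\boxdim(\partial B)<k$ are equidecomposable by translations.
\end{theorem}

Later work has made the pieces increasingly regular. For a closed disk and a closed square, Grabowski, M\'ath\'e and Pikhurko~\cite{GMP17} made them Lebesgue measurable, and Marks and Unger~\cite{MU} made them Borel. M\'ath\'e, Noel and Pikhurko~\cite{MNP} obtained Boolean combinations of $F_\sigma$ sets which have positive measure and boundaries of upper Minkowski dimension at most $1.987$. In the setting of Theorem~\ref{th:L}, their bound on the dimension is $k-\zeta$ for a small explicit $\zeta>0$. Most recently, Unger, Varadarajan and Weilacher~\cite{UVW} obtained pieces that are both $F_\sigma$ and $G_\delta$. They asked whether Boolean combinations of open sets are possible~\cite[Question~1.2]{UVW}.

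We answer this question affirmatively and determine how small the dimension of the boundaries can be. Recall that a set is \emph{locally closed} if it is the intersection of an open set and a closed set.

\begin{theorem}\label{th:circle}
The following statements hold for a closed disk and a closed square of the same area.
\begin{enumerate}[(a)]
\item They are equidecomposable by isometries so that every piece is locally closed, has positive measure and has boundary of upper Minkowski dimension $1$.
\item There is a constant $C$ such that, for all large $N$, they are equidecomposable by translations with at most $N$ pieces, each of which is locally closed, has positive measure, and has boundary of Hausdorff dimension $1$ and upper Minkowski dimension at most $1+C/N$.
\item In every equidecomposition by translations with $N$ pieces, some piece has boundary of upper Minkowski dimension at least $1+1/(4N)$.
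\end{enumerate}
\end{theorem}

Thus dimension $1$ is attainable, but only with the help of rotations. Parts (a) and (b) are special cases of our main result, which strengthens both~\cite[Theorem~1.3]{MNP} and the general equidecomposition theorem of~\cite{UVW}.

\begin{theorem}\label{th:main}
Let $k\ge1$ and $0<s<k$. Let $A,B\subseteq\R^k$ be bounded sets with $\lambda(A)=\lambda(B)>0$ and $\boxdim(\partial A),\boxdim(\partial B)\le s$. Then there is $C$ such that, for every $0<\e<1$, the sets $A$ and $B$ have an equidecomposition by translations with at most $C/\e$ pieces and all of the following properties:
\begin{enumerate}[(a)]
\item the boundary of every piece has upper Minkowski dimension at most $s+\e$ and Hausdorff dimension at most $s$;
\item every piece is a countable union of Boolean combinations of open sets and translates of $A$ and $B$, and is locally closed if $A$ and $B$ are Boolean combinations of open sets;
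\item every piece has positive measure, provided that
\begin{equation}\label{eq:c}
\lambda\bigl(\{t\in\R^k:(A+t)\cap B\text{ is non-empty and null}\}\bigr)=0.
\end{equation}
\end{enumerate}
If $k\ge2$, then there is also an equidecomposition by isometries that satisfies (a)--(c) with $\e=0$, and with isometric copies in place of translates in (b).
\end{theorem}

The boundaries of the pieces always cover $\partial A$, and their images cover $\partial B$. So the last statement is best possible for every pair $A,B$ to which it applies. For translations, Theorem~\ref{th:circle}(c) shows that in general one can neither remove $\e$ nor improve the order of the bound $C/\e$. Condition~\eqref{eq:c} is the one introduced in~\cite{MNP}.

Rotations also allow us to relax the assumption on the boundaries. A set is \emph{Jordan measurable} if it is bounded and its boundary is null.

\begin{theorem}\label{th:weak}
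Let $A,B\subseteq\R^k$ be bounded sets with $\lambda(A)=\lambda(B)>0$.
\begin{enumerate}[(a)]
\item If $k\ge3$ and $A,B$ are Jordan measurable, then they are equidecomposable with Jordan measurable pieces.
\item If $k\ge3$ and $A,B$ are Borel sets with non-empty interiors, then they are equidecomposable with Borel pieces.
\item There is an absolute constant $b$ such that, if $k=2$ and the $r$-neighbourhood of $\partial A\cup\partial B$ has measure $O(\log^{-b}(1/r))$ as $r\to0$, then $A$ and $B$ are equidecomposable with Jordan measurable pieces.
\end{enumerate}
\end{theorem}

The analogue of Parts (a) and (b) for Lebesgue measurable pieces is due to Grabowski, M\'ath\'e and Pikhurko~\cite{GMP22}. The Jordan and Borel versions are noted as unknown in~\cite[Section~1]{MNP}. Part (b) implies the uniqueness of Lebesgue measure as a normalised, finitely additive, isometry-invariant measure on the bounded Borel sets. It is therefore closely related to Slutsky's recent solution of the Borel Ruziewicz problem~\cite{Slutsky}, and we claim no priority for any overlap with that work. In the plane, Jordan measurability alone is not enough, by examples of Laczkovich~\cite{L03}. We do not determine the best constants $C$ and $b$ above.

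\subsection{Historical Background}

Banach and Tarski~\cite{BT} proved that, for $k\ge3$, all bounded subsets of $\R^k$ with non-empty interior are equidecomposable. In the plane, equidecomposable measurable sets have equal area, which led to Tarski's question. Dubins, Hirsch and Karush~\cite{DHK} showed that the circle cannot be squared with Jordan domains, even if boundaries are ignored. Theorem~\ref{th:circle}(c) can be seen as a quantitative form of their observation that convex circular arcs cannot be made to disappear.

The proofs in~\cite{GMP17,MNP,MU,UVW} build on Laczkovich's discrepancy estimates, and the last three proceed by rounding real-valued flows. Marks and Unger have also announced a circle squaring with algebraic translations and $9216$ pieces~\cite{MUtalk}. We make no attempt to compete with this number.

\subsection{Some Ideas Behind the Proof of Theorem~\ref{th:main}}

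Our proof uses neither discrepancy nor Theorem~\ref{th:L}. Place $A$ and $B$ so that they share a cube $W$, which will serve as a workspace.

First, we process $A\setminus W$ and $B\setminus W$ by an infinite sequence of simple \emph{moves}. A move cancels a common part of the two current sets and translates some of the rest. We alternate between cancelling most of the measure and packing what is left into a much smaller ball. This is a quantitative version of the classical exhaustion argument for countable equidecompositions (cf.~\cite{BT}). It uses infinitely many translations, but the later ones act only on very small balls.

Next, we write each of these translations as a word in a fixed finite set of isometries. Precision $\delta$ costs about $\delta^{-O(1/d)}$ letters with $O(d)$ translations, and only a power of $\log(1/\delta)$ letters if rotations are allowed. This difference accounts for the two versions of the theorem.

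Finally, we carry out each word along a \emph{track}, which is a chain of disjoint balls in $W$. As in Hilbert's hotel, the equidecomposition advances the contents of all balls by one step at the same time. The balls accumulate only on a compact set of very small dimension, and away from this set the pieces look locally like those of a finite dissection. Encoding countably many maps of small support by finitely many is reminiscent of the distortion arguments of Calegari and Freedman~\cite{CF}.

\subsection{Organisation}

Section~\ref{sec:prelim} contains the definitions. The words, tracks and moves are constructed in Sections~\ref{sec:words}, \ref{sec:tracks} and~\ref{sec:round}. Theorems~\ref{th:main}, \ref{th:circle} and~\ref{th:weak} are proved in Sections~\ref{sec:main}, \ref{sec:circle} and~\ref{sec:weak}. The only deep result that we use is the spectral gap for rotations of spheres, which is needed only for Theorem~\ref{th:weak}(a) and (b).

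\section{Preliminaries}\label{sec:prelim}

We write $D(x,r)$ for the closed Euclidean ball with centre $x$ and radius $r$, and $D(r):=D(0,r)$. The first standard basis vector is $e$. Cubes are axis-parallel and half-open unless stated otherwise, and a \emph{$\delta$-cell} is a cube $\delta(n+[0,1)^k)$ with $n\in\Z^k$. All isometries in our constructions preserve orientation. All constants may depend on $k$.

\subsection{Neighbourhoods of Boundaries}

For a bounded set $X$, let
\[
\omega_r(X):=\lambda(\{x:\dist(x,\partial X)<r\}).
\]
Then $\boxdim(\partial X)\le s$ if and only if $\omega_r(X)\le r^{k-s-o(1)}$ as $r\to0$.

\begin{lemma}\label{lem:omega}
Let $X,Y$ be bounded measurable sets.
\begin{enumerate}[(i)]
\item Each of $X\cup Y$, $X\cap Y$ and $X\setminus Y$ has $\omega_r$ at most $\omega_r(X)+\omega_r(Y)$.
\item $\omega_r(X\setminus Y)+\omega_r(Y\setminus X)\le\omega_r(X)+\omega_r(Y)$.
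\item If $|v|<r$, then $\lambda(X\mathbin{\triangle}(X+v))\le\omega_r(X)$.
\item The number of $\delta$-cells whose closures meet $\partial X$ is $O(\omega_\delta(X)/\delta^k)$.
\item Translate $m$ of the $\delta$-cells to pairwise disjoint positions, and let $X'$ be the union of the translated intersections of these cells with $X$. Then $\omega_r(X')\le\omega_r(X)+O(m\delta^{k-1}r)$ for $r\le\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
A point $x$ is counted by $\omega_r(X)$ exactly when $\ind_X$ is non-constant on the open ball of radius $r$ around $x$. This gives (i) and (iii). If $\ind_X$ or $\ind_Y$ is constant on a ball, then $X\setminus Y$ or $Y\setminus X$ misses that ball, which gives (ii). Every cell in (iv) contributes $\Omega(\delta^k)$ to $\omega_\delta(X)$. In (v), the points within distance $r$ of the boundaries of the translated cells have measure $O(m\delta^{k-1}r)$. The open ball around any other point lies in one translated cell or misses all of them.
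\end{proof}

\subsection{Words and Thin Sets}

A \emph{word} over a set $G$ of isometries is a finite sequence $w=(g_1,\dots,g_L)$ of \emph{letters} from $G$. Its \emph{value} is $g_L\circ\dots\circ g_1$, and its \emph{trace} is
\[
\tr(w):=\{g_l\circ\dots\circ g_1(0):0\le l\le L\}.
\]
We identify a translation with its vector. Since the letters are isometries,
\begin{equation}\label{eq:start}
g_l\circ\dots\circ g_1(x)\in\tr(w)+D(|x|)\quad\text{for all $x$ and $l$.}
\end{equation}

A set $Q$ is \emph{$(K,\eta)$-thin} if $Q\subseteq D(K)$ and $N_r(Q)\le Kr^{-\eta}$ for all $0<r\le1$. The sum of an $(O(1),\eta)$-thin set and an $(O(1),\eta')$-thin set is $(O(1),\eta+\eta')$-thin.

\subsection{Moves and Mosaics}

\begin{defn}
A \emph{state} is a pair of bounded measurable sets of equal measure. A \emph{move} from the state $(X_j,Y_j)$ to the state $(X_{j+1},Y_{j+1})$, \emph{using} the isometries $h_{j,1},\dots,h_{j,p}$, is given by partitions
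\begin{equation}\label{eq:move}
\begin{aligned}
X_j&=Z_j\sqcup\bigsqcup_{i=1}^pX_{j,i},&\qquad X_{j+1}&=\bigsqcup_{i=1}^ph_{j,i}(X_{j,i}),\\
Y_j&=Z_j\sqcup\bigsqcup_{i=1}^pY_{j,i},& Y_{j+1}&=\bigsqcup_{i=1}^ph_{j,i}(Y_{j,i}).
\end{aligned}
\end{equation}
The measurable sets $Z_j$, $X_{j,i}$ and $Y_{j,i}$, which may be empty, are the \emph{parts} of the move. We say that $Z_j$ is \emph{cancelled}.
\end{defn}

A \emph{copy} of a set means a translate when only translations are allowed, and an isometric image otherwise. A set is \emph{polyhedral} if it is a Boolean combination of finitely many half-spaces.

\begin{defn}
Given $A$ and $B$, a \emph{mosaic} is a bounded set of the form $\bigcup_{l=1}^m(P_l\cap S_l)$, where the $P_l$ are pairwise disjoint polyhedral sets and each $S_l$ is $\R^k$ or a copy of $A$ or $B$.
\end{defn}

Mosaics are preserved by taking copies and by adding, removing or intersecting with a bounded polyhedral set. A finite union of mosaics that lie in disjoint cubes is a mosaic. The boundary of a mosaic is covered by finitely many hyperplanes and copies of $\partial A$ and $\partial B$.

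\section{Short Words with Thin Traces}\label{sec:words}

\subsection{Translations}

For $d\ge2$, let $\theta=\theta_d\in(1/2,2/3)$ be the solution of $\theta+\theta^2+\dots+\theta^d=1$. It is an algebraic integer, and $\theta^{d+1}=2\theta-1$.

\begin{lemma}\label{lem:trans}
For every $\eta>0$ there are $K$ and $d_0$ such that the following holds for all $d\ge d_0$. There are words $w_0,w_1,\dots$ over the translations of $\R$ by $\pm1,\pm\theta,\dots,\pm\theta^d$ such that $w_j$ has value $\theta^j$ and length at most $3^{j/d}$, and $\bigcup_j\tr(w_j)$ is $(K,\eta)$-thin.
\end{lemma}

\begin{proof}
For $j\le d$, let $w_j$ be the single letter $\theta^j$. For $j>d$, let $w_j$ consist of two copies of $w_{j-d}$ followed by $w_{j-d-1}$ with all its letters negated. The claims on values and lengths follow by induction.

Put $P_j:=\tr(w_j)\cup(-\tr(w_j))$. For $j>d$, every point of $P_j$ is within $2\theta^{j-d}$ of some $P_{j'}$ with $j'<j$. Fix $m\ge0$. By iterating, we see that every point of $\bigcup_jP_j$ is within $\sum_{i>m}2\theta^i\le4\theta^m$ of $\bigcup_{j\le m+d}P_j$. If $m<j\le d$, then $P_j\subseteq[-\theta^m,\theta^m]$. There are at most $2m+1$ other indices $j\le m+d$, and each has $|P_j|=O(3^{m/d})$. Hence $\bigcup_jP_j\subseteq[-6,6]$ and
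\[
N_{5\theta^m}\Bigl(\bigcup_jP_j\Bigr)=O\bigl((m+1)3^{m/d}\bigr)
\]
with an absolute implied constant. Since $\theta<2/3$, the lemma follows.
\end{proof}

\subsection{Rotations}

Identify $\R^2$ with $\mathbb C$ and put $\zeta:=(3+4i)/5$. Let $G_0$ consist of the translations by the units $\pm1,\pm i$ and the two rotations $z\mapsto\zeta^{\pm1}z$.

\begin{lemma}\label{lem:rot}
For every $\eta>0$ there are $K$ and words $w_{j,u}$ over $G_0$, for all $j\ge0$ and all units $u$, such that $w_{j,u}$ has value $5^{-j}u$ and length at most $K(j+1)^K$, and $\bigcup_{j,u}\tr(w_{j,u})$ is $(K,\eta)$-thin.
\end{lemma}

\begin{proof}
We first ignore the traces. Let $\pi:=2+i$, so that $5=\pi\bar\pi$ and $\zeta=\pi/\bar\pi$. The element $\pi$ is invertible in $\Z[i]/(\bar\pi)\cong\Z/5\Z$. So, if $z\in\pi^{-p}\bar\pi^{-q}\Z[i]$ with $p\ge0$ and $q\ge1$, then $z-c\zeta^q\in\pi^{-p}\bar\pi^{-(q-1)}\Z[i]$ for some $c\in\{0,\dots,4\}$. In the same way, we can lower $p$ by subtracting a multiple of $\zeta^{-p}$. Therefore
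\[
5^{-j}u=\sum_{l=-j}^jc_l\zeta^l,
\]
where $c_l\in\{0,\dots,4\}$ for $l\ne0$, and $c_0\in\Z[i]$ satisfies $|c_0|\le8j+1$. Now rotate by $\zeta^{-j}$, add $c_j,c_{j-1},\dots,c_{-j}$ with a rotation by $\zeta$ between consecutive additions, and rotate by $\zeta^{-j}$ again. This gives a word $v_{j,u}$ of value $5^{-j}u$ and length at most $C(j+1)$, where $C$ is absolute.

Fix $m$ so large that $\ell:=C(m+1)$ satisfies $4\ell\le(5^m/2)^\eta$. Let $\Phi$ be the substitution that replaces each translation letter $u$ by $v_{m,u}$ and keeps the rotation letters. It multiplies lengths by at most $\ell$, and it conjugates values by the dilation $z\mapsto5^{-m}z$. With $h:=\lfloor\log_2j\rfloor$, put
\[
w_{j,u}:=\Phi^h(v_{j-hm,u}).
\]
For the finitely many $j$ with $j=0$ or $j<hm$, put $w_{j,u}:=v_{j,u}$ instead; these $j$ can be ignored below. The word $w_{j,u}$ has value $5^{-j}u$ and length at most $C(j+1)\ell^h$, which is polynomial in $j$.

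Let $F_n:=\bigcup_{g\in G_0}\tr(\Phi^n(g))$, so that $|F_n|=O(\ell^n)$. Let $\rad(w)$ be the largest norm of a point of $\tr(w)$. By~\eqref{eq:start},
\[
\tr(\Phi^n(w))\subseteq F_n+D(5^{-mn}\rad(w)).
\]
The case $n=1$ gives $\rad(\Phi(w))\le\ell+5^{-m}\rad(w)$, whence $\rad(\Phi^n(w))\le2\ell+5^{-mn}\rad(w)$. If $h\ge n$, it follows that $\tr(w_{j,u})$ lies within distance
\[
2\ell\,5^{-mn}+C\,2^{h+1}5^{-mh}=O\bigl((2/5^m)^n\bigr)
\]
of $F_n$. The words with $h<n$ have $O((4\ell)^n)$ letters in total. So, for every $n$, all the traces are covered by $O((4\ell)^n)$ balls of radius $O((2/5^m)^n)$. The lemma follows from the choice of $m$.
\end{proof}

The next statement covers both cases. The value $d=\infty$, with $1/d=0$, stands for the case in which rotations are allowed.

\begin{corollary}\label{cor:words}
For every $\eta>0$ there are $K$ and $d_0$ with the following property. Let $d\ge d_0$ be an integer, or let $d=\infty$ and $k\ge2$. Then there are a finite set $G_d$ of isometries of $\R^k$ and a $(K,\eta)$-thin set $Q_d$ such that, for every $0<\gamma<1/2$, some set $\Lambda=-\Lambda\subseteq\R^k$ containing $0$ satisfies:
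\begin{enumerate}[(i)]
\item every point of $D(1)$ is within $\gamma$ of a point of $\Lambda$;
\item every $v\in\Lambda$ is the value of a word over $G_d$ of length at most $K\log^K(2/\gamma)\,\gamma^{-K/d}$ whose trace lies in $Q_d+D(|v|)$.
\end{enumerate}
For finite $d$, the set $G_d$ consists of at most $Kd$ translations.
\end{corollary}

\begin{proof}
Use Lemma~\ref{lem:trans} on each coordinate axis, or Lemma~\ref{lem:rot} in each coordinate plane; in the latter case put $\theta:=1/5$. This gives words for $\pm\theta^j$ times each basis vector. Let $Q_d$ be the union of their traces. Take the least $m$ with $\sqrt k\,\theta^m\le\gamma$, so that $m=O(\log(2/\gamma))$. Let $\Lambda$ consist of the vectors all of whose coordinates have the form $\pm\sum_{j=0}^mc_j\theta^j$ with $c_j\in\{0,\dots,4\}$. Greedy expansion gives (i). For (ii), concatenate at most $4k(m+1)$ of the above words. All partial sums of their values have norm at most $|v|$, so~\eqref{eq:start} gives the claim on the trace.
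\end{proof}

\section{Tracks}\label{sec:tracks}

\subsection{Construction of the Tracks}

We keep the successive positions of a word apart by adding to each of them an offset that encodes the time. The offsets come from the following lemma.

\begin{lemma}\label{lem:clock}
For every $\eta>0$ there are $K'$, a finite set $H\subseteq\R$, a $(K',\eta)$-thin set $P\subseteq\R$ and points $x_1,x_2,\ldots\in P$ such that, for every $t\ge1$:
\begin{enumerate}[(i)]
\item $|x_t-x_{t'}|\ge t^{-K'}/K'$ for all $t'\ne t$;
\item there is a path in $P$ from $0$ to $x_t$ with increments in $H$ that has at most $K't^{K'}$ points, any two of which are at least $t^{-K'}/K'$ apart.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:trans} with $\eta/2$, and fix $d\ge d_0$ so large that $\alpha:=\theta_d^d$ satisfies $\alpha\le1/4$ and $3\alpha^{\eta/2}\le1$. The set $P_0$ of all finite sums $\sum_{i\ge0}c_i\alpha^i$ with $c_i\in\{0,1,2\}$ is then $(O(1),\eta/2)$-thin. Let $P:=P_0+\bigcup_j\tr(w_j)$. If $t=2^h+\sum_{i<h}c_i2^i$ in binary, put
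\[
x_t:=2\alpha^h+\sum_{i<h}c_i\alpha^i.
\]
For $t'\neq t$, the digit sequences of $x_t$ and $x_{t'}$ first differ at some position $i\le h$. Hence $|x_t-x_{t'}|\ge\alpha^i-2\alpha^{i+1}/(1-\alpha)\ge\alpha^h/3$, which gives (i).

Concatenate the words $w_{di}$ according to the digits of $x_t$, and erase the loops from the resulting walk. We get a path in $P$ from $0$ to $x_t$ with at most $3^{h+1}$ steps. The difference of two of its points is a non-zero algebraic integer of degree at most $d$ whose conjugates are all $O(3^h)$. Its norm is a non-zero integer, so the difference has modulus $\Omega(3^{-hd})$. This gives (ii).
\end{proof}

It is important that the constant $M$ in the next lemma does not depend on $G$.

\begin{lemma}\label{lem:tracks}
Let $p,K\ge1$, let $0<\eta\le1/10$, and let $\mathcal R\subseteq SO(k)$ be a finite set containing the identity. Then there is $M\ge1$ with the following property.

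Let $G$ be a finite non-empty set of isometries with linear parts in $\mathcal R$, let $Q$ be $(K,\eta)$-thin, let $\rho_1\ge\rho_2\ge\dots>0$, and let $L_1,L_2,\dots$ be positive integers. For $j\ge1$ and $1\le i\le p$, let $h_{j,i}$ be the value of a word over $G$ of length at most $L_j$ with trace in $Q+D(\rho_j)$. Put $T_j:=L_1+\dots+L_j$ and suppose that
\begin{equation}\label{eq:small}
MT_j^M\rho_j\le1\quad\text{for all $j$.}
\end{equation}
Then there are points $z_1,z_2,\dots$ and, for each pair $(j,i)$, a word $(f_1,\dots,f_m)$ with $m\le MT_j^M$, called a \emph{track}, such that the following statements hold.
\begin{enumerate}[(i)]
\item $f_m\circ\dots\circ f_1(z_j+x)=z_{j+1}+h_{j,i}(x)$ for all $x$.
\item The tracks use at most $M|G|$ distinct letters altogether, all with linear parts in $\mathcal R$.
\item Let the \emph{balls of index $j$} be the \emph{station} $D(z_j,\rho_j)$ and its images under the maps $f_l\circ\dots\circ f_1$ with $1\le l<m$, for all $p$ tracks $(j,i)$. After their radii are doubled, the balls of all indices are pairwise disjoint and lie in $D(M)$.
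\item There is a compact set $E$ with $\boxdim(E)\le3\eta$ such that the centre of every ball of index $j$ is within $\rho_j$ of $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Implied constants depend only on $k,p,K,\eta$ and $\mathcal R$. Take $K'$, $P$ and $(x_t)$ from Lemma~\ref{lem:clock}. Choose $\xi_0,\xi_1\in[1,2]$ independently and uniformly at random, and write $\xi_t$ for $\xi_{t\bmod2}$. With $T_0:=0$, put
\[
u_t:=\xi_tx_te,\qquad z_j:=u_{2T_{j-1}+1}.
\]

Fix $i$. Pad the word for $h_{j,i}$ with identity letters to length $2L_j$, and denote its letters by $g_t$ for $2T_{j-1}<t\le2T_j$. Let $R_t$ be the linear part of $g_t$, and let $q_t$ be the image of $0$ under the letters of this word up to and including $g_t$. At each time $t$ we define two finite sequences of points, the \emph{first} and the \emph{second leg}:
\begin{align*}
&q_t+R_tu_t+\xi_{t+1}\,y\,e,&&\text{as $y$ runs along the path from $0$ to $x_{t+1}$;}\\
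&q_t+u_{t+1}+\xi_t\,y\,R_te,&&\text{as $y$ runs back along the path from $x_t$ to $0$.}
\end{align*}
The first leg ends where the second begins, and the second ends at $q_t+u_{t+1}$. The first leg begins at $g_t(z_j)$ if $t=2T_{j-1}+1$, and at $g_t(q_{t-1}+u_t)$ otherwise. So, by alternately applying a letter and walking along two legs, we travel from $z_j$ to $h_{j,i}(0)+z_{j+1}$.

The \emph{type} of a leg records $i$, whether the leg is first or second, the parity of $t$, and $R_t$. There are $O(1)$ types. Put $r_t:=c\,t^{-2K'-4}$, where $c>0$ is a small constant. Once $c$ is fixed, we take $M$ so large that~\eqref{eq:small} implies
\begin{equation}\label{eq:rt}
5\rho_j\le r_t\quad\text{for all }t\le2T_j.
\end{equation}

Fix a leg at time $t$, where $2T_{j-1}<t\le2T_j$. We bound the probability that it comes within $r_t$ of a leg of the same type at some time $t'>t$. For first legs, the difference of two such points is
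\[
\xi_t(x_t-x_{t'})R_te+(q_t-q_{t'})+\xi_{t+1}(y-y')e,\qquad y,y'\in P.
\]
Condition on $\xi_{t+1}$. If this difference has norm at most $r_t$, then $|\xi_t\,aR_te+z|\le3r_t$ for some
\[
a\in\{x_t-x_{t'}:t'>t\},\qquad z\in Q-Q+\xi_{t+1}(P-P)e.
\]
These two sets are $(O(1),\eta)$-thin and $(O(1),4\eta)$-thin. Replace $a$ and $z$ by nearest points of maximal $r_t$-separated subsets. This leaves $O(r_t^{-5\eta})$ pairs $(a,z)$, one of which must satisfy $|\xi_t\,aR_te+z|\le6r_t$. As $|a|\ge t^{-K'}/K'$, each pair confines $\xi_t$ to an interval of length $O(t^{K'}r_t)$. So the probability is $O(t^{K'}r_t^{1/2})=O(\sqrt c\,t^{-2})$. For second legs, the difference is
\[
\xi_{t+1}(x_{t+1}-x_{t'+1})e+(q_t-q_{t'})+\xi_t(y-y')R_te,
\]
and conditioning on $\xi_t$ gives the same bound. There are $2p$ legs at each time. Thus, if $c$ is small, we can fix $\xi_0,\xi_1$ so that none of these events occurs. By Lemma~\ref{lem:clock}, for small $c$, distinct points of one leg at time $t$ are also more than $r_t$ apart, and so are $u_t$ and $u_{t'}$ for odd $t<t'$.

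All the legs and all the points $z_j$ lie in some ball $D(C)$ with $C=O(1)$. Assign a vector of norm $O(1)$ to each type, so that these vectors and $0$ are pairwise more than $2C+4$ apart. Translate every leg by the vector of its type. The track $(j,i)$ starts at $z_j$, visits the points of its translated legs in order, and ends at $h_{j,i}(0)+z_{j+1}$. Each of its steps is a translation from a list of size $O(1)$, or a letter $g_t$ composed on both sides with such translations. This gives (ii), and Lemma~\ref{lem:clock}(ii) gives the bound on $m$. The value of the track has the same linear part as $h_{j,i}$, which gives (i). Statement (iii) follows from~\eqref{eq:rt} and the separation proved above. Finally, (iv) holds when $E$ is the closure of the union of $\xi_1Pe$ and finitely many translates of sets of the form $Q+\xi_tPR_te+\xi_{t+1}Pe$.
\end{proof}

\subsection{Equidecompositions from Tracks}\label{sec:assemble}

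Suppose that we are given an infinite sequence of moves~\eqref{eq:move} whose isometries satisfy the assumptions of Lemma~\ref{lem:tracks}, and that $X_j\cup Y_j\subseteq D(\rho_j)$ for all $j$. Suppose also that a cube $W$ satisfies $D(6M)\subseteq W\subseteq\interior A\cap\interior B$, and that
\begin{equation}\label{eq:initial}
A\setminus W=A'\sqcup A'',\quad B\setminus W=B'\sqcup B'',\qquad A'\sim B',\quad A''\sim X_1,\quad B''\sim Y_1,
\end{equation}
where each $\sim$ denotes a given equidecomposition. We now construct an equidecomposition of $A$ and $B$.

Take any $z\in D(1)$ and put $z':=z+3Me$. Translate the system of balls of Lemma~\ref{lem:tracks} by $z$ and by $z'$, obtaining two disjoint systems in $W$. We define certain sets, called \emph{loads}, and move each of them by an isometry.
\begin{itemize}
\item For each $j$, the load $z+z_j+Z_j$ is translated to $z'+z_j+Z_j$.
\item For each track $(j,i)$, write $F_l:=f_l\circ\dots\circ f_1$. For $1\le l\le m$, the load $z+F_{l-1}(z_j+X_{j,i})$ is moved forwards to $z+F_l(z_j+X_{j,i})$, and the load $z'+F_l(z_j+Y_{j,i})$ is moved backwards to $z'+F_{l-1}(z_j+Y_{j,i})$. We use $f_l$ and $f_l^{-1}$, conjugated by the translations $z$ and $z'$ respectively.
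\end{itemize}
Put $X^*:=z+z_1+X_1$ and $Y^*:=z'+z_1+Y_1$, and let $U$ be the union of $Y^*$ and all the loads.

\begin{lemma}\label{lem:assemble}
The loads partition $U\setminus Y^*$, and their images partition $U\setminus X^*$.
\end{lemma}

\begin{proof}
A ball that is not a station contains one load and one image, and these coincide. For the stations we use~\eqref{eq:move} and Lemma~\ref{lem:tracks}(i). In the $j$-th station of the first system, the loads partition $z+z_j+X_j$. So do the images if $j\ge2$, and there are no images if $j=1$. In the $j$-th station of the second system, the images partition $z'+z_j+Y_j$. So do the loads if $j\ge2$, and there are no loads if $j=1$.
\end{proof}

At most $2M|G|+1$ isometries are used, and each ball contains at most $p+1$ loads. So we can group the loads into $O(|G|)$ pieces, each of which is moved by one isometry and has at most one load in each ball. Together with the piece $W\setminus U$, which stays fixed, they equidecompose $W\setminus Y^*$ and $W\setminus X^*$. By~\eqref{eq:initial}, corresponding terms of
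\[
A=A'\sqcup A''\sqcup Y^*\sqcup(W\setminus Y^*),\qquad
B=B'\sqcup X^*\sqcup B''\sqcup(W\setminus X^*)
\]
are equidecomposable. This is our equidecomposition of $A$ and $B$. We call the pieces of the first three terms \emph{initial}.

Every load is a copy of a part of some move $j$, and lies in a ball of index $j$ or $j+1$. The family of all balls is locally finite outside $E^*:=(E+z)\cup(E+z')$. Hence every non-initial piece $S$ satisfies
\begin{equation}\label{eq:bdry}
\partial S\subseteq\partial W\cup\partial Y^*\cup E^*\cup\bigcup_{\text{loads }V}\partial V.
\end{equation}

\section{Cancelling and Packing}\label{sec:round}

The following lemma shrinks a state by a short sequence of moves while creating little new boundary.

\begin{lemma}\label{lem:round}
The following holds for every sufficiently large constant $C_0=C_0(k)$. Let $0<\delta\le\sigma\le\rho\le1/C_0$. Let $\Lambda=-\Lambda$ contain $0$ and a point within $\delta^{k+1}$ of each point of $D(1)$. Let $(X,Y)$ be a state consisting of mosaics in $D(\rho)$ with $\omega_\delta(X)+\omega_\delta(Y)\le\sigma^k$. Then there is a non-empty sequence of at most $C_0(\rho/\sigma)^{2k}\log(2/\delta)$ moves from $(X,Y)$ to a state $(X',Y')$ such that:
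\begin{enumerate}[(i)]
\item each move uses the identity and one translation from $\Lambda\cap D(C_0\rho)$;
\item all states lie in $D(C_0\rho)$, and $X'\cup Y'\subseteq D(C_0\sigma)$;
\item all parts, and the sets in all states, are mosaics;
\item for $r\le\delta$ and every part $S$, both $\omega_r(S)$ and $\omega_r(X')+\omega_r(Y')$ are at most $\omega_r(X)+\omega_r(Y)+C_0\sigma^kr/\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Cancelling.} Let $F_0$ and $F_0'$ be the unions of the $\delta$-cells whose closures lie in $\interior X$ and in $\interior Y$, respectively. By Lemma~\ref{lem:omega}(iv), the closures of $O((\sigma/\delta)^k)$ cells meet $\partial X$. These cells cover $X\setminus F_0$, and their boundaries cover $\partial F_0$. The same holds for $Y$. So $X\setminus F_0$ and $Y\setminus F_0'$ have measure $O(\sigma^k)$, and the pair $(F,F')=(F_0,F_0')$ satisfies
\begin{equation}\label{eq:F}
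\omega_r(F)+\omega_r(F')=O(\sigma^kr/\delta)\quad\text{for }r\le\delta.
\end{equation}

During this phase the state will be $((X\setminus F_0)\cup F,\,(Y\setminus F_0')\cup F')$, for polyhedral sets $F\subseteq F_0$ and $F'\subseteq F_0'$ satisfying~\eqref{eq:F}. Suppose that $\lambda(F),\lambda(F')\ge C_1\sigma^k$, where $C_1$ is a large constant. The function $v\mapsto\lambda((F+v)\cap F')$ vanishes outside $D(2\rho)$ and has integral $\lambda(F)\lambda(F')$. So it takes a value $\Omega(C_1^2\sigma^{2k}/\rho^k)$. By Lemma~\ref{lem:omega}(iii) and~\eqref{eq:F} with $r=2\delta^{k+1}$, passing to a nearby point of $\Lambda$ changes this value by $O(\sigma^k\delta^k)=O(\sigma^{2k}/\rho^k)$. Hence some $v\in\Lambda\cap D(2\rho)$ satisfies
\[
\lambda((F+v)\cap F')\ge\sigma^{2k}/\rho^k.
\]
We make two moves. The first translates the whole first set of the state by $v$. The second cancels $(F+v)\cap F'$ and translates the rest of the first set back. This replaces $F$ by $F\setminus(F'-v)$ and $F'$ by $F'\setminus(F+v)$. By Lemma~\ref{lem:omega}(ii), the left-hand side of~\eqref{eq:F} does not increase.

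After $O((\rho/\sigma)^{2k})$ repetitions, one of $F,F'$ has measure less than $C_1\sigma^k$. The two sets of the resulting state $(\widetilde X,\widetilde Y)$ have equal measure, so both have measure $O(\sigma^k)$. By Lemma~\ref{lem:omega}(i) and~\eqref{eq:F}, this state and all parts so far satisfy the bound in (iv), with a constant that depends only on $k$.

\emph{Packing.} By the previous paragraph and Lemma~\ref{lem:omega}(iv), the set $\widetilde X$ meets $m=O((\sigma/\delta)^k)$ cells. We translate each of these cells once, together with its contents. Call a point \emph{free} if it lies in $D(C_2\sigma)$ and is more than $2\sqrt k\,\delta$ away from the current centres of all $m$ cells. If the constant $C_2$ is large, then the free points always have measure at least $\sigma^k$.

For each cell that has not yet been moved, the vectors that take its centre to a free point form a set of measure at least $\sigma^k$ in $D(O(\rho))\subseteq D(1)$. By averaging, one vector does this for a proportion $\Omega((\sigma/\rho)^k)$ of these cells. Replace it by a nearby $v\in\Lambda$, and translate the corresponding cells by $v$. They remain disjoint from each other and from all other cells, so this is a move. After $O((\rho/\sigma)^k\log(2/\delta))$ such moves, all cells lie in $D(O(\sigma))$. Then do the same for $\widetilde Y$.

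Every set that occurs in this phase arises from $\widetilde X$ or $\widetilde Y$ by a single application of the operation in Lemma~\ref{lem:omega}(v). This gives (iv), and (i)--(iii) hold by construction. If no move has been made, add a trivial one.
\end{proof}

\section{Proof of Theorem~\ref{th:main}}\label{sec:main}

\subsection{The Setting}\label{sec:setting}

The sets $A$ and $B$ have positive measure and null boundaries, so their interiors are non-empty. In particular $s\ge k-1$, and so $a:=k-s\in(0,1]$.

Put $\eta:=\min\{1/10,s/3\}$ and take $K$ and $d_0$ from Corollary~\ref{cor:words}. We use a finite $d$ for the statement about translations and $d=\infty$ for the statement about isometries. Let $\mathcal R$ be the set of linear parts of the elements of $G_d$, and take $M$ from Lemma~\ref{lem:tracks} with $p=2$. Note that $M$ is the same for all finite $d$. After scaling $A$ and $B$ by a common factor and translating them, we have a cube $W$ with $D(6M)\subseteq W\subseteq\interior A\cap\interior B$. Then
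\[
\omega(r):=\omega_r(A\setminus W)+\omega_r(B\setminus W)\le r^{a-o(1)}.
\]

Let $\delta_n:=2^{-n^2}$. Choose a non-increasing sequence $\epsilon_n\to0$ with $\epsilon_n\ge n^{-1/2}$ and $2\omega(\delta_n)\le\delta_n^{a-\epsilon_n}$. Define $\sigma_n$ and $\tau_n$ by
\[
\sigma_n^k:=\delta_n^a\prod_{m=1}^n2^{(2m-1)\epsilon_m},\qquad\tau_n:=\sigma_n^k/\delta_n.
\]
The product is at least $\delta_n^{-\epsilon_n}$. Thus we have
\begin{equation}\label{eq:par}
\delta_n\le\sigma_n\le\sigma_{n-1},\quad\omega(\delta_n)\le\sigma_n^k/2\quad\text{for large $n$},\qquad\sigma_n\to0,\qquad\tau_n/\tau_{n-1}\to\infty.
\end{equation}
Moreover, $\sigma_n^k=\delta_n^{a-o(1)}$ and $\sigma_{n-1}/\sigma_n\le4^n$.

\subsection{The Equidecomposition}\label{sec:construction}

Let $n_0$ be large and put $\delta:=\delta_{n_0}$. Pair off as many as possible of the $\delta$-cells contained in $A\setminus W$ with $\delta$-cells contained in $B\setminus W$. Let $A'$ and $B'$ be the unions of the paired cells, and let $A''$ and $B''$ be the remainders. These have equal measure, and one of them contains no cell. By Lemma~\ref{lem:omega}(iv), each of them meets $O((\sigma_{n_0}/\delta)^k)$ cells. Translate the cells meeting $A''$, with their contents, to disjoint positions in $D(C_0\sigma_{n_0})$, and do the same for $B''$. Here $C_0=C_0(k)$ is large and satisfies Lemma~\ref{lem:round}. We obtain a state $(X_1,Y_1)$ of mosaics for which~\eqref{eq:initial} holds.

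For $n=n_0+1,n_0+2,\dots$, \emph{round $n$} applies Lemma~\ref{lem:round} to the current state with
\[
(\delta,\sigma,\rho)=(\delta_n,\sigma_n,C_0\sigma_{n-1}),
\]
and with $\Lambda$ given by Corollary~\ref{cor:words} for $\gamma=\delta_n^{k+1}$. To see that this is possible, we show by induction that the state $(X,Y)$ after round $n$ satisfies
\begin{equation}\label{eq:ind}
\omega_r(X)+\omega_r(Y)\le\omega(r)+C_0r\sum_{m=n_0}^n\tau_m\quad\text{for }r\le\delta_n.
\end{equation}
For $n=n_0$, that is, for $(X_1,Y_1)$, this is Lemma~\ref{lem:omega}(v). If $n_0$ is large, then $C_0\sum_{m=n_0}^{n-1}\tau_m\le\tau_n/2$ by~\eqref{eq:par}. So~\eqref{eq:ind} for $n-1$ gives $\omega_{\delta_n}(X)+\omega_{\delta_n}(Y)\le\sigma_n^k$. Hence Lemma~\ref{lem:round} applies in round $n$, and it gives~\eqref{eq:ind} for $n$. The same estimates show that
\begin{equation}\label{eq:parts}
\omega_{\delta_n}(S)\le(C_0+1)\sigma_n^k\quad\text{for every part $S$ of a move in a round $m\le n$.}
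\end{equation}

Number all moves consecutively. If move $j$ belongs to round $n$, put $\rho_j:=C_0^2\sigma_{n-1}$, and let $L_j$ be the bound of Corollary~\ref{cor:words}(ii), rounded up. Then $X_j\cup Y_j\subseteq D(\rho_j)$, and the words for move $j$ have traces in $Q_d+D(\rho_j)$. Round $n$ has $2^{O(n)}$ moves, so
\[
T_j\le2^{C_3n}\delta_n^{-C_3/d}
\]
for a constant $C_3$ that depends on neither $d$ nor $n_0$. Put $\beta:=C_3M/d$. Fix $d_1\ge d_0$ with $C_3M/d_1\le a/(2k)$. For all $d\ge d_1$, including $d=\infty$,
\[
MT_j^M\rho_j\le\delta_n^{a/(2k)-o(1)},
\]
uniformly in $d$. So we can fix $n_0$, the same for all finite $d\ge d_1$, such that~\eqref{eq:small} holds.

Section~\ref{sec:assemble} now gives an equidecomposition of $A$ and $B$. The initial pieces and the loads are mosaics. If $d$ is finite, then only translations are used. In that case there are $O(d)$ pieces, because the number of initial pieces does not depend on $d$. Given $\e$, take $d:=\max\{d_1,\lceil C_3M/\e\rceil\}$, so that $\beta\le\e$ and there are $O(1/\e)$ pieces. For $d=\infty$ we have $\beta=0$.

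\subsection{Dimension of Boundaries}

The boundary of a mosaic has upper Minkowski dimension at most $s$, and so does $E^*$. This deals with the initial pieces. By~\eqref{eq:bdry}, it also gives the bound on the Hausdorff dimension for all pieces. It remains to show that the union of the boundaries of all loads has upper Minkowski dimension at most $s+\beta$.

We estimate the measure of the $r$-neighbourhood of this union. Since $\log\delta_{n+1}/\log\delta_n\to1$, it is enough to take $r=\delta_n$. By the bound on the lengths of the tracks, round $m$ gives rise to at most $\delta_m^{-\beta-o(1)}$ loads. We split the rounds into three groups.
\begin{itemize}
\item By~\eqref{eq:parts}, the rounds $m\le n$ contribute at most $\delta_n^{-\beta-o(1)}\sigma_n^k=r^{a-\beta-o(1)}$.
\item If $m>n$ and $\sigma_{m-1}\ge r$, then the $r$-neighbourhood of each load of round $m$ lies in a ball of radius $O(\sigma_{m-1})$. Since $\beta\le a/2$, these rounds contribute at most $\sum_{m>n}\delta_m^{a-\beta-o(1)}\le r^{a-\beta-o(1)}$.
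\item The loads of all other rounds lie within $O(r)$ of $E^*$. Together they contribute at most $r^{k-3\eta-o(1)}\le r^{a-o(1)}$.
\end{itemize}
The total is at most $r^{k-(s+\beta)-o(1)}$, which proves Part (a).

\subsection{Borel Complexity}

A set is locally closed if and only if it is relatively closed in some neighbourhood of each of its points. The balls of Section~\ref{sec:assemble} have pairwise disjoint open neighbourhoods. Hence, if we choose one locally closed subset of each ball, then the union of these subsets is locally closed. In particular, the set $W_0$ of points of $W$ that lie in no ball is a disjoint union of two locally closed sets.

Every non-initial piece other than $W\setminus U$ is a union of mosaics, one in each ball. The piece $W\setminus U$ is the union of $W_0$ and, for each ball, the complement of a mosaic in that ball. This proves the first statement of Part (b).

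Now let $A$ and $B$ be Boolean combinations of open sets. Choose $q$ so that each of $A$, $B$, $\R^k\setminus A$ and $\R^k\setminus B$ is a disjoint union of at most $q$ locally closed sets. We claim that every mosaic, and its complement, is a disjoint union of at most $(k+1)q$ locally closed sets. Indeed, the hyperplanes that define its polyhedral sets partition $\R^k$ into finitely many relatively open faces. On each face, the mosaic agrees with $\emptyset$, with $\R^k$, or with a copy of $A$ or $B$. No face meets the closure of another face of the same dimension. So a union of locally closed sets, one from each face of a given dimension, is locally closed. The claim follows.

Consequently, every piece $S$ is a disjoint union of at most $(k+1)q+2$ locally closed sets $S_l$. Replace $S$ by $\interior S$ and the sets $S_l\cap\partial S$. These sets are locally closed, and their boundaries lie in $\partial S$. This proves Part (b), preserves Part (a), and multiplies the number of pieces by at most a constant.

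\subsection{Pieces of Positive Measure}

Assume~\eqref{eq:c} and discard the empty pieces. As in~\cite{MNP}, we first arrange that every isometry $g$ in use satisfies $\lambda(g(A)\cap B)>0$. This is clear for the translations between paired cells. It is also clear for the isometries of the non-initial pieces, because they map a point of $W$ into $W$. The remaining isometries are translations by vectors $t\pm z$, where $z\in D(1)$ is the point chosen in Section~\ref{sec:assemble} and $t$ ranges over a finite set that does not depend on $z$. For almost every $z$, none of these vectors lies in the null set in~\eqref{eq:c}. Fix such a $z$.

Let $S$ be a null piece, moved by $g$. All pieces are Jordan measurable, and two distinct isometries agree only on a null set. So there are pieces $S'$ and $S''$, moved by $g'$ and $g''$, and a point $x\in\interior S'$ such that $g(x)\in g''(\interior S'')$ and either $g'=g$ or $g'(x)\ne g(x)$. Let $O$ be a small open ball around $x$, and transfer $O$ from $S'$ to $S$. If $g'=g$, nothing more is needed. Otherwise $O':=(g'')^{-1}g(O)$ is a ball in the interior of $S''$ that is disjoint from $O$. Remove $O'$ from $S''$ and make it a new piece, moved onto $g'(O)$.

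The result is again an equidecomposition. The new piece $O'$ and the modified pieces $S$, $S'$ and $S''$ have positive measure. Parts (a) and (b) are preserved; for $S\cup O$, note that the closures of $S$ and $O$ are disjoint. Treating all null pieces in turn at most doubles the number of pieces. This proves Part (c) and completes the proof of Theorem~\ref{th:main}.\qed

\section{Proof of Theorem~\ref{th:circle}}\label{sec:circle}

Let $A=D(1)\subseteq\R^2$ and let $B$ be the square. The set in~\eqref{eq:c} lies in the boundary of the convex set $B-A$, so it is null. Also, the boundary of a bounded planar set with non-empty interior has Hausdorff dimension at least $1$. Thus Parts (a) and (b) follow from Theorem~\ref{th:main} with $s=1$.

For Part (c), let $A=\bigsqcup_{i=1}^NA_i$ and $B=\bigsqcup_{i=1}^N(A_i+t_i)$, and put $\Gamma:=\bigcup_i\partial A_i$. It is enough to show that $\boxdim(\Gamma)\ge1+1/(4N)$. In the language of~\cite{MU}, the jump of $\ind_A$ across the circle is the source of a flow on $\Z^N$, and this flow must travel far before it can be absorbed. Implied constants in this section may depend on $N$.

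\subsection{Choosing a Scale}

For $n\in\Z^N$, let $\pi(n):=\sum_in_it_i$. Let $I_R:=\{-R,\dots,R\}^N$. Fix a large integer $L$ and put
\[
V:=|I_{4L}|,\qquad m(r):=|\{n\in I_{4L}:|\pi(n)|\le r\}|,\qquad\delta_0:=c_0V^{-4},
\]
where $c_0>0$ is a small constant. Among the numbers $2^j\delta_0$ with $j\ge0$, let $\delta$ maximise $m(\delta)/\sqrt\delta$. Since $1\le m(r)\le V$, we have $\delta\le V^2\delta_0$. Therefore
\begin{equation}\label{eq:scale}
V\sqrt\delta\le\sqrt{c_0},\qquad L=\Omega(\delta^{-1/(4N)}),\qquad m(2^j\delta)\le2^{j/2}m(\delta)\quad\text{for all }j\ge0.
\end{equation}
Split $I_{4L}$ into $8^N$ boxes of $\ell_\infty$-diameter at most $L$, and split $D(\delta)$ into nine sets of diameter at most $\delta$. By the pigeonhole principle and by taking differences,
\begin{equation}\label{eq:sources}
|\{n\in I_L:|\pi(n)|\le\delta\}|=\Omega(m(\delta)).
\end{equation}

\subsection{Good Directions}

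Let $u$ be a uniformly random unit vector and let $v\in\R^2$. If $\dist(u+v,\partial A)\le6\delta$, then $\bigl|2u\cdot v+|v|^2\bigr|\le13\delta$. This event has probability $O(\min\{1,\delta/|v|\})$ if $|v|\le1$, and $O(\sqrt\delta)$ if $|v|>1$. The event $\dist(u+v,\partial B)\le2\delta$ has probability $O(\sqrt\delta)$, because $\partial B$ lies in four lines. By~\eqref{eq:scale}, the quantity
\[
\mu(u):=|\{n\in I_{4L}:\dist(u+\pi(n),\partial A)\le6\delta\}|
\]
has expectation $O\bigl(\sum_{j\ge0}2^{-j}m(2^j\delta)+V\sqrt\delta\bigr)=O(m(\delta))$.

Call $u$ \emph{good} if $\mu(u)\le Cm(\delta)$ and, for all $n\in I_{4L}$, the point $u+\pi(n)$ is more than $2\delta$ away from $\partial B$, and also from $\partial A$ when $|\pi(n)|>1$. If $C$ is large and $c_0$ is small, then $u$ is good with probability at least $1/2$. So there is a $\delta$-separated set $\mathcal U$ of $\Omega(1/\delta)$ good vectors.

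\subsection{Counting Boundary Points}

Fix $u\in\mathcal U$. For $X\subseteq\R^2$ and $n\in\Z^N$, put
\[
\Delta_X(n):=\ind_X\bigl(\pi(n)+(1-2\delta)u\bigr)-\ind_X\bigl(\pi(n)+(1+2\delta)u\bigr).
\]
If $\Delta_X(n)\ne0$, then $u+\pi(n)$ is within $2\delta$ of $\partial X$. As $u$ is good and $A$ is convex, we have $\Delta_B=0$ and $\Delta_A\ge0$ on $I_{4L}$. Also, $\Delta_A(n)=1$ whenever $|\pi(n)|\le\delta$. With $e_1,\dots,e_N$ denoting the standard basis of $\Z^N$, the equidecomposition gives
\[
\Delta_A(n)-\Delta_B(n)=\sum_{i=1}^N\bigl(\Delta_{A_i}(n)-\Delta_{A_i}(n-e_i)\bigr).
\]
Sum this over $n\in I_R$, where $L\le R<2L$. By~\eqref{eq:sources}, the left-hand side is $\Omega(m(\delta))$. The right-hand side telescopes to a sum of terms $\pm\Delta_{A_i}(n)$ with $n\in I_{2L}$ and $n_i\in\{R,-R-1\}$. Each term has modulus at most $1$, and different values of $R$ involve different pairs $(i,n)$. So $\Omega(Lm(\delta))$ vectors $n\in I_{2L}$ satisfy $\dist(u+\pi(n),\Gamma)\le2\delta$. Altogether, there are $\Omega(Lm(\delta)/\delta)$ such pairs $(u,n)\in\mathcal U\times I_{2L}$.

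Cover $\Gamma$ by $N_\delta(\Gamma)$ disks of radius $\delta$, and triple their radii. For each of our pairs, $u+\pi(n)$ lies in one of the enlarged disks. Suppose that $(u,n)$ and $(u',n')$ give points in the same disk. Then $|u+\pi(n-n')-u'|\le6\delta$, so $n-n'$ is counted by $\mu(u)$. Given $(u,n)$, this leaves $O(m(\delta))$ choices for $n'$, and then $O(1)$ choices for $u'\in\mathcal U$. Hence
\[
N_\delta(\Gamma)=\Omega(L/\delta)=\Omega\bigl(\delta^{-1-1/(4N)}\bigr).
\]
Since $\delta\to0$ as $L\to\infty$, Part (c) follows.\qed

\section{Proof of Theorem~\ref{th:weak}}\label{sec:weak}

\subsection{The Plane}

For Part (c), follow Sections~\ref{sec:setting} and~\ref{sec:construction} with $\eta:=1/10$ and $d:=\infty$, so that $K$ and $M$ are absolute constants. Fix $b>2(K+1)M$. This time put $\delta_n:=2^{-2^n}$ and $\sigma_n:=C2^{-bn/2}$. Since $\omega(r)=O(\log^{-b}(1/r))$, the conditions~\eqref{eq:par} hold if $C$ is large. So the rounds can be carried out as before. Round $n$ now has $O(2^n)$ moves, each with $L_j=O(2^{Kn})$. Thus $T_j=O(2^{(K+1)n})$, while $\rho_j=O(2^{-bn/2})$. Hence~\eqref{eq:small} holds if $n_0$ is large. All mosaics are Jordan measurable, and so the pieces are Jordan measurable by~\eqref{eq:bdry}.

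\subsection{Cancelling and Packing with a Spectral Gap}

For $k\ge3$ we replace Lemma~\ref{lem:round} by a statement that does not involve boundaries. We use the spectral gap theorem of Margulis~\cite{Margulis} and Sullivan~\cite{Sullivan} (for $k\ge5$) and Drinfeld~\cite{Drinfeld} (for $k=3,4$), in the following standard form.

\begin{theorem}[\cite{Drinfeld,Margulis,Sullivan}]\label{th:gap}
For $k\ge3$ and $\e>0$ there are $R_1,\dots,R_m\in SO(k)$ such that the operator $f\mapsto\frac1m\sum_if\circ R_i$ on $L^2(\mathbb S^{k-1})$ is within $\e$, in operator norm, of the orthogonal projection onto the constant functions.
\end{theorem}

Expansion in $\R^k$ was derived from this theorem, and applied to equidecompositions, in~\cite{GMP22}. The proof of Part (ii) below serves endangered cubes before they are requested. This idea comes from on-line routing in non-blocking networks~\cite{ALM,FFP}. Let $I:=[-2^{-k},2^{-k})^k\subseteq D(1)$.

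\begin{lemma}\label{lem:gap}
For $k\ge3$ there are $\kappa,c>0$ and a finite set $\Sigma^*$ of isometries such that the following statements hold for all measurable $X,Y\subseteq I$.
\begin{enumerate}[(i)]
\item If $\lambda(X),\lambda(Y)\ge\kappa$, then $\lambda(g(X)\cap Y)\ge c$ for some $g\in\Sigma^*$.
\item If $\lambda(X)\le\kappa$, then $X$ is covered by countably many disjoint cubes that can be moved by elements of $\Sigma^*$ to disjoint positions in $\frac15I$. If $X$ is Jordan measurable, then finitely many cubes suffice.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $R,R'\in SO(k)$ be independent and Haar distributed, and put
\[
g(x):=R'\bigl(R(x-3e)+3e\bigr)-3e,\qquad\mathcal Pf(x):=\mathbb E\,f(g(x)).
\]
Let $x\in D(1)$ and $r:=|x-3e|\in[2,4]$. Then $g(x)\in D(10)$ and $|g(x)+3e|^2=r^2+9+6rt$, where $t\in[-1,1]$ has density proportional to $(1-t^2)^{(k-3)/2}$. So, uniformly in $x$, the density of $|g(x)+3e|^2$ is bounded above, and is bounded away from $0$ on $[4,16]$. The law of $g(x)+3e$ is rotation invariant. Hence the density of $g(x)$ at $y$ is $O(|y+3e|^{2-k})$, and it is at least some $c_1>0$ on $D(1)$. In particular, $\sup_{D(1)}\mathcal P\ind_U\to0$ as $\lambda(U)\to0$.

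Choose $\gamma>0$ so that $\frac15I$ contains $(4k+1)^k$ disjoint closed balls of radius $2\gamma$. Choose a finite set $H$ with $D(10)\subseteq D(\gamma)-H$. Choose $\kappa_0>0$ so that $\mathcal P\ind_{U-H}\le1/4$ on $D(1)$ whenever $\lambda(U)\le\kappa_0$, and put $\kappa:=\kappa_0/(4(8k)^k)$.

Now let $R$ and $R'$ range over the rotations of Theorem~\ref{th:gap} instead. This gives a finite multiset $\Sigma$ of isometries $g$. By polar coordinates, its averaging operator $\mathcal T$ satisfies $\|\mathcal T-\mathcal P\|\le2\e$ on $L^2(\R^k)$. For measurable $U$, let
\[
U^\sharp:=\{x\in I:g(x)\in U-H\text{ for at least half of the }g\in\Sigma\}.
\]
If $\lambda(U)\le\kappa_0$, then $(\mathcal T-\mathcal P)\ind_{U-H}\ge1/4$ on $U^\sharp$, and so $\lambda(U^\sharp)\le64\e^2|H|\lambda(U)$. Fix $\e\le c_1\kappa^2/4$ so small that
\begin{equation}\label{eq:sharp}
\lambda(U^\sharp)\le\frac{\lambda(U)}{2(8k)^k}\quad\text{whenever }\lambda(U)\le\kappa_0.
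\end{equation}
In (i), the average of $\lambda(g(X)\cap Y)$ over $\Sigma$ is $\langle\mathcal T\ind_Y,\ind_X\rangle\ge c_1\kappa^2-2\e\ge c_1\kappa^2/2$. So (i) holds as long as $\Sigma^*\supseteq\Sigma$.

For (ii), cover $X$ by dyadic cubes $O_1,O_2,\ldots\subseteq I$ of total measure at most $2\kappa$, using finitely many if $X$ is Jordan measurable. We work in stages, one for each $O_n$. Choose a non-increasing sequence of powers of two $\delta_n\le\gamma/k$ such that $O_n$ is a union of $\delta_n$-cells. The \emph{zone} of a $\delta$-cell is the concentric closed cube of side $4k\delta$. If an isometry takes the centre of a $\delta$-cell $J$ into a $\delta$-cell $S$, then the image of $J$ lies within $\ell_\infty$-distance $k\delta$ of the centre of $S$.

In stage $n$ we \emph{select} some $\delta_n$-cells in $I$ and match them bijectively with some $\delta_n$-cells called \emph{slots}. A cell $J$ with centre $c_J$ may be matched only with a cell $S$ that is \emph{available} to it. This means that, for some $g\in\Sigma$ and $v\in H$, the point $g(c_J)+v$ lies in $S\cap D(\gamma)$ and outside the zones of all slots of earlier stages. At any moment, let $V$ be the union of the cells selected so far, and let $U$ be the union of the zones of the slots so far, both taken over all stages. The rule for stage $n$ is as follows.
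\begin{quote}
While some $\delta_n$-cell $J\subseteq I\setminus V$ meets $O_n\cup U^\sharp$, select it, and enlarge the matching of this stage along an augmenting path that starts at $J$.
\end{quote}
An augmentation keeps all existing slots and adds one, so $U$ only grows. We show by induction that $\lambda(V)\le4\kappa$ throughout and that the augmenting path always exists.

Let $U^+$ be the union of the zones with their sides doubled. When $J$ is about to be selected, we have $\lambda(U^+)\le(8k)^k\lambda(V)\le\kappa_0$. A $\delta_n$-cell in $I$ that meets $U^\sharp$ is contained in $(U^+)^\sharp$, because every zone has side at least $4k\delta_n$. The same was true when the earlier cells were selected. Thus $V\cup J\subseteq\bigcup_lO_l\cup(U^+)^\sharp$, and~\eqref{eq:sharp} gives $\lambda(V\cup J)\le2\kappa+\lambda(V)/2\le4\kappa$.

Next we verify Hall's condition for the cells selected in stage $n$, including $J$. Let $\mathcal J$ be a non-empty family of them, and let $U'$ be the union of the zones of all cells available to members of $\mathcal J$. Let $U_0$ be the value of $U$ at the start of the stage. By the rule, $U_0^\sharp$ is covered by cells selected in earlier stages. So the centre $c'$ of any $J'\in\mathcal J$ satisfies $g(c')\notin U_0-H$ for more than half of the $g\in\Sigma$. For each such $g$, pick $v\in H$ with $g(c')+v\in D(\gamma)$. The cell containing this point is available to $J'$, and its zone contains $g(J')+v$. Hence $\bigcup\mathcal J\subseteq(U')^\sharp$. If fewer than $|\mathcal J|$ cells were available, then we would have $\lambda(U')\le(4k)^k\lambda(\bigcup\mathcal J)\le\kappa_0$, contradicting~\eqref{eq:sharp}. By Hall's theorem, some matching covers all selected cells of this stage. So the augmenting path exists.

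Each stage terminates, and the selected cells are disjoint and cover $X$. Move each selected cell by an isometry $x\mapsto g(x)+v$ that witnesses the availability of its final slot. All images lie in $D(2\gamma)$. Images from different stages are disjoint, because the centre of the later image lies outside the zone of the earlier slot. Colour the slot $\delta_n(m+[0,1)^k)$ by the residue of $m\in\Z^k$ modulo $4k+1$. Two images from the same stage whose slots have the same colour are disjoint. Finally, translate each of the $(4k+1)^k$ colour classes into its own ball in $\frac15I$. The isometries used belong to a finite set that does not depend on $X$.
\end{proof}

\subsection{Dimension at Least Three}

We now prove Parts (a) and (b) together. For $n\in\Z$, round $n$ will take a state in $5^{-n}I$ to a state in $5^{-n-1}I$. We describe round $0$; the others are obtained from it by dilation.

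While the current state $(X,Y)$ has $\lambda(X)>\kappa$, take $g$ from Lemma~\ref{lem:gap}(i) and make two moves. The first applies $g$ to $X$. The second cancels $g(X)\cap Y$ and applies $g^{-1}$ to the rest of $g(X)$. After a bounded number of repetitions, we have $\lambda(X)=\lambda(Y)\le\kappa$. By Lemma~\ref{lem:gap}(ii), one further move then packs both sets into $\frac15I$. If the sets at the start of the round are Jordan measurable, or Borel, then so are all parts and all later states.

The moves of round $n$ use only the isometries $x\mapsto Rx+5^{-n}v$, where $(R,v)$ ranges over a list of some length $p$ that depends only on $k$. For each non-zero coordinate $v_l$ of each such $v$, take the words of Lemma~\ref{lem:rot} with $\eta=1/10$. Conjugate them by the dilation with factor $v_l$, and let them act in a coordinate plane whose real axis is the $l$-th axis. Let $G$ consist of the resulting letters and the rotations $R$. For $n\ge1$, we write each isometry of round $n$ as the letter $R$ followed by at most $k$ of these words. The length is $n^{O(1)}$. By~\eqref{eq:start}, the trace lies within $O(5^{-n})$ of a fixed $(O(1),1/10)$-thin set.

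Consider only the rounds $n\ge n_0$, and put $\rho_j:=C5^{-n}$ for the moves $j$ of round $n$, where $C$ is a large constant. Since $T_j=n^{O(1)}$, the assumptions of Lemma~\ref{lem:tracks} hold if $n_0$ is large. Both $M$ and $n_0$ depend only on $k$.

In both parts of the theorem, $A$ and $B$ have non-empty interiors. So, after scaling and translating, we have a cube $W$ as in Section~\ref{sec:assemble}. The state $(A\setminus W,B\setminus W)$ lies in $5^{-n}I$ for some $n<n_0$. Carry out the rounds $n,\dots,n_0-1$, and call the resulting state $(X_1,Y_1)$. Composing these finitely many moves gives~\eqref{eq:initial}, where $A'$ and $B'$ consist of the points that get cancelled. Now apply Section~\ref{sec:assemble} to the remaining rounds. In Part (b), the pieces are Borel by construction. In Part (a), the initial pieces and the countably many loads have null boundaries, and $E^*$ is null. So all pieces are Jordan measurable by~\eqref{eq:bdry}.\qed

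\end{document}
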